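\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\out}{{\rm out}}
\newcommand{\inn}{{\rm in}}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}

\title[Stability of Sobolev inequalities without compactness]{Stability of optimal Sobolev inequalities on closed manifolds without compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

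\begin{document}
\begin{abstract}
We prove that on every closed real-analytic Riemannian manifold of dimension $d\ge3$ the deficit in the optimal Sobolev inequality of Hebey and Vaugon controls a power of the $W^{1,2}$-distance from extremal functions and concentrated bubbles. Nothing is assumed about the optimal constants, or about the existence or compactness of extremals. For smooth metrics the statement is false in every dimension $d\ge6$. The main step is a \L ojasiewicz--Simon inequality at a bubble which requires no non-degeneracy. To obtain it, we show that the reduced equations belong to a quasi-analytic class of the kind used by Ilyashenko for limit cycles.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

For $d>2$ and $2^*:=2d/(d-2)$, let ${\sf S}_d$ be the best constant in the Euclidean Sobolev inequality $\|u\|_{L^{2^*}}\le{\sf S}_d\|\nabla u\|_{L^2}$. By \cite{Aubin1,Talenti}, equality holds exactly for the multiples of the translates and dilates of
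\[
U(y):=(1+|y|^2)^{-\kappa},\qquad \kappa:=\tfrac{d-2}2 .
\]
Bianchi and Egnell \cite{BE} proved that the deficit controls the squared distance from this family, and stereographic projection carries their theorem to the round sphere.

Now let $(M,g)$ be a closed connected Riemannian manifold of dimension $d$. Hebey and Vaugon \cite{HV96} showed that ${\sf S}_d$ remains admissible once a lower order term is added. Thus there is a least constant $B^{\rm opt}>0$ such that
\begin{equation}\label{eq:HV}
\mathcal Q(u):=\frac{{\sf S}_d^2\|\nabla u\|_{L^2}^2+B^{\rm opt}\|u\|_{L^2}^2}{\|u\|_{L^{2^*}}^2}\ge1,\qquad\forall u\in W^{1,2}(M)\setminus\{0\}.
\end{equation}
This is one of the two optimal critical inequalities of the AB-program \cite{Hebey}. In the other, the coefficient of $\|u\|_{L^2}^2$ is fixed to be ${\rm Vol}_g(M)^{-2/d}$, and one looks for the least coefficient $A^{\rm opt}\ge{\sf S}_d^2$ of the gradient term. We study the following question:
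\begin{center}
Does \eqref{eq:HV} have a Bianchi--Egnell theorem on an arbitrary closed manifold?
\end{center}
The quotient $\mathcal Q$ is close to $1$ near the set $\mathcal M$ of extremal functions, which may be empty. It is also close to $1$ near the bubbles
\[
U_{\lambda,z}:=\Big(\frac{\lambda}{\lambda^2+{\sf d}_g(z,\cdot)^2}\Big)^{\kappa},\qquad z\in M,\ \lambda\in(0,1],
\]
when $\lambda$ is small. A global answer has to account for both possibilities.

Nobili and Parise \cite{NP} proved stability under hypotheses which keep the bubbles out of the argument. They obtained a global estimate for the $A$-inequality when $A^{\rm opt}>{\sf S}_d^2$. For \eqref{eq:HV} they obtained an estimate for functions already close to $\mathcal M$, provided that $d\ge4$ and
\begin{equation}\label{eq:strict}
B^{\rm opt}>c_d{\sf S}_d^2\max_M{\rm R}_g,\qquad c_d:=\tfrac{d-2}{4(d-1)} ,
\end{equation}
where ${\rm R}_g$ is the scalar curvature. Under \eqref{eq:strict}, extremals exist and are compact up to normalization \cite{DD}. Both hypotheses can fail. For instance, every conformal class contains a metric with $A^{\rm opt}={\sf S}_d^2$ when $d\ge4$ \cite{DD}.

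\smallskip
\noindent\textbf{Statement of the main results}.
We write $\|\cdot\|$ for the $W^{1,2}(M)$-norm and set
\[
\dist(u):=\min\Big\{\inf_{v\in\mathcal M}\frac{\|u-v\|}{\|u\|},\ \inf_{c\in\R,\,\lambda,\,z}\Big(\frac{\|u-cU_{\lambda,z}\|}{\|u\|}+\lambda\Big)\Big\}\le1,
\]
with $\inf\varnothing=+\infty$. Note that the scale $\lambda$ is part of the distance. In particular, $\mathcal Q(u)\to1$ whenever $\dist(u)\to0$. Our first result is the quantitative converse.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a closed connected real-analytic Riemannian manifold of dimension $d>2$. Then there are $C>0$ and $\gamma\ge0$, depending on $(M,g)$, such that
\begin{equation}\label{eq:main}
\mathcal Q(u)-1\ge C\dist(u)^{2+\gamma},\qquad\forall u\in W^{1,2}(M)\setminus\{0\}.
\end{equation}
\end{theorem}

If $A^{\rm opt}={\sf S}_d^2$, then $B^{\rm opt}={\rm Vol}_g(M)^{-2/d}$ and the $A$-inequality is \eqref{eq:HV}. Theorem \ref{thm:main} therefore also covers the case left out of \cite[Theorem 1.1]{NP}. So on an analytic manifold both optimal critical inequalities are always stable.

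The core of the proof is a statement about critical points, in which minimality plays no role. Let $p:=2^*-1$, let $a$ be a function on $M$, and put $P:=-\Delta_g+a$ and
\[
I(u):=\int_M\Big(\frac12|\nabla u|^2+\frac a2u^2-\frac{d(d-2)}{2^*}|u|^{2^*}\Big)\,d{\rm Vol}_g,\qquad \Gamma(u):=\|I'(u)\|_{H^{-1}} .
\]
With $E_0:=\int_{\R^d}U^{2^*}$, the energy of a Euclidean bubble is $I_0:=(d-2)E_0$. Let $\mathcal S$ be the set of positive solutions of $Pv=d(d-2)v^p$ with $I(v)=I_0$, that is, with $\int_M v^{2^*}=E_0$. Define
\[
\mathfrak d(u):=\min\Big\{\inf_{v\in\mathcal S}\|u-v\|,\ \inf_{\lambda,z}\big(\|u-U_{\lambda,z}\|+\lambda\big)\Big\}.
\]

\begin{theorem}\label{thm:LS}
Let $(M,g)$ be as in Theorem \ref{thm:main}, and let $a$ be real-analytic with $P$ coercive. There are $\varepsilon,\theta,C>0$ such that, if $\|u-U_{\lambda,z}\|+\lambda\le\varepsilon$ for some $\lambda,z$, then
\[
\mathfrak d(u)+|I(u)-I_0|\le C\,\Gamma(u)^\theta .
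\]
In particular, every solution close to a sufficiently concentrated bubble has energy exactly $I_0$.
\end{theorem}

The last assertion is false for smooth metrics when $d\ge25$, by the examples in \cite{Brendle,BM}. The \L ojasiewicz argument of \cite{NP} uses only the analyticity of the nonlinearity, so one might still hope that Theorem \ref{thm:main} holds for smooth metrics. It does not.

\begin{theorem}\label{thm:smooth}
For every $d\ge6$ there is a smooth metric on $\S^d$ for which $\mathcal M=\varnothing$ and \eqref{eq:main} fails for all $C>0$ and $\gamma\ge0$.
\end{theorem}

We do not know whether such metrics exist for $d\le5$. Our exponents are not explicit, and we do not treat configurations with several bubbles, which do not arise in Theorem \ref{thm:main}.

Here is the idea behind Theorem \ref{thm:LS}. Near a bubble, a Lyapunov--Schmidt reduction leaves $d+1$ equations in the scale $\lambda$ and the centre $\xi$. The potential, the Weyl tensor and the mass contribute to them with competing signs, so no leading term can be singled out. Nor can the \L ojasiewicz inequality be applied at $\lambda=0$, since the expansion contains logarithms and there is no reason for it to converge. However, a concentrated solution has a cylindrical neck of length $\zeta=\log(1/\lambda)$, and we can make this length complex by bending the neck at its midpoint. The ellipticity then degenerates only polynomially in $|\zeta|$, while the nonlinear and curvature terms at the midpoint are exponentially small. The reduced equations thus extend holomorphically to a domain which is almost a half-plane. By the Phragm\'en--Lindel\"of principle they are determined by their expansion, and this is enough for a \L ojasiewicz inequality.

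\smallskip
\noindent\textbf{Comparison with related works}.
The use of \L ojasiewicz inequalities in geometric analysis goes back to Simon \cite{Simon}. They were applied to stability problems on manifolds in \cite{CES,ENS,NP}, always near a compact set of minimizers. Frank \cite{Frank} showed that the exponent can exceed $2$. Stability under Ricci lower bounds is a different problem, for which we refer to \cite{NV,FV}.

Inequalities near bubbles have been proved by Malchiodi, Rupflin and Sharp \cite{MRS} for $H$-surfaces, by Chen and Kim \cite{CK} for the Yamabe equation, and by Jin, Xiong and Zhou \cite{JXZ} for the Yamabe functional on bounded domains; see also \cite{RW}. As far as we know, all such results rest on an explicit non-vanishing leading term in the reduced problem. Theorem \ref{thm:LS} needs none, and it allows a non-compact set of exact solutions.

Several ideas are borrowed. The quasi-analytic class, and the domains on which it lives, come from Ilyashenko's work on Dulac's problem \cite{Il}. Versions in several variables appear in \cite{KRS}, and Kaiser \cite{Kaiser} used them for harmonic functions near corners of planar domains. Bending the neck is a form of complex scaling \cite{SZ}. The formal expansion uses the methods of \cite{Mazzeo,Melrose}. The proof of Proposition \ref{prop:Loj} is modelled on Greenberg's approximation theorem \cite{Greenberg}. The construction for Theorem \ref{thm:smooth} uses the critical functions of Hebey and Vaugon \cite{HV01}. It also follows \cite{Brendle} in placing a sequence of small perturbations in disjoint balls.

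\section{Properties of concentrating solutions}

In this section $(M,g)$ and $a$ are as in Theorem \ref{thm:LS}. We construct the reduced equations near a fixed point of $M$, extend them to complex scales, and expand them as $\lambda\to0$.

\subsection{Coordinates and model operators}
Multiplying $g$ by a large constant and dividing $a$ by the same constant only rescales the problem. We may therefore assume that an analytic chart identifies a neighbourhood of the fixed point with $\{|x|<5\}\subset\R^d$, that $g_{ij}(0)=\delta_{ij}$, and that $g_{ij}$, $g^{ij}$, $\sqrt{\det g}$ and $a$ extend holomorphically to the complex ball of radius $5$. Take a cut-off $\chi$ equal to $1$ on $\{|x|\le3\}$ and supported in $\{|x|<4\}$. For small $\xi\in\R^d$, the formula
\[
\Theta_\xi(x):=x+\chi(x)\big(\xi+g(\xi)^{-1/2}x-x\big)
\]
defines a diffeomorphism of $M$ with $\Theta_\xi(0)=\xi$. Let $g_\xi$ and $P_\xi$ be the pull-backs of $g$ and $P$, so that $g_\xi(0)$ is the identity matrix. Their coefficients are smooth on $M$ and extend holomorphically to $\xi$ in a polydisc $\D\subset\C^d$ centred at $0$. They are jointly holomorphic in $(x,\xi)$ for complex $|x|<2$. We shall shrink $\D$ finitely many times. All objects in this section are holomorphic in $\xi\in\D$, and all estimates are uniform in $\xi$.

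Set $Z_0:=\kappa U+y\cdot\nabla U$ and $Z_l:=\partial_lU$ for $1\le l\le d$. These functions span the kernel of $-\Delta-d(d+2)U^{p-1}$ in $\dot W^{1,2}(\R^d)$ \cite{BE}. Let $\Xi_l$ be the product of $Z_l$ with a fixed non-negative, non-zero cut-off supported in $\{|y|<1\}$. The matrix $(\int\Xi_lZ_{l'})$ is then invertible. Given $\lambda=e^{-\zeta}$ and $\xi$, we look for $u$ and $\mu=(\mu_0,\dots,\mu_d)$ with
\begin{equation}\label{eq:red}
P_\xi u=d(d-2)u^p+\lambda^{\kappa-d}\sum_l\mu_l\Xi_l(x/\lambda),\qquad
\int_{\R^d}\Xi_l(y)\big(\lambda^\kappa u(\lambda y)-U(y)\big)\,dy=0\quad\forall l .
\end{equation}

Fix a smooth positive function $r$ on $M\setminus\{0\}$ equal to $|x|$ for $|x|\le1$. Fix also a smooth positive function $s$ on $\R^d$ equal to $1/|y|$ for $|y|\ge1$. With $y=x/\lambda$ we have $rs=\lambda$ on the neck $\{\lambda\le|x|\le1\}$. We use this relation to redefine $r$ on $\{|x|<\lambda\}$ and to define $s$ outside $\{|x|\le1\}$. The substitution $u=\lambda^\kappa r^{2-d}\phi$ turns \eqref{eq:red} into
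\begin{equation}\label{eq:phi}
\cP\phi=d(d-2)s^2\phi^p+s^{-d}\sum_l\mu_l\Xi_l,\qquad\int_{\R^d}\Xi_l\,(s^{d-2}\phi-U)\,dy=0\quad\forall l,
\end{equation}
where $\cP:=r^dP_\xi r^{2-d}$. This operator has three useful forms.
\begin{itemize}
\item Outside $\{|x|<\lambda\}$ it coincides with an operator $\cP_\out$ on $M\setminus\{0\}$ which does not depend on $\lambda$.
\item On the neck, with $x=e^{-t}\vartheta$ and $\vartheta\in\S^{d-1}$,
\begin{equation}\label{eq:neck}
\cP=\cL_0+r\mathcal R,\qquad \cL_0:=-\partial_t^2-(d-2)\partial_t-\Delta_\vartheta .
\end{equation}
Here $\mathcal R$ has order two in $(\partial_t,\partial_\vartheta)$, and its coefficients are smooth in $\vartheta$ and holomorphic in $r$ for $|r|<2$.
\item On $\{|x|\le1\}$ we have $\cP=s^{-d}P^\lambda_\xi s^{d-2}$, where $P_\xi^\lambda$ is $\lambda^2P_\xi$ written in the variable $y$. Its coefficients are holomorphic in $\lambda$, and $P^0_\xi=-\Delta_y$.
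\end{itemize}
On spherical harmonics of degree $\ell$ we have $\cL_0=-(\partial_t-\ell)(\partial_t+\ell+d-2)$. So the indicial roots are integers and do not depend on $\xi$.

We give $M\setminus\{0\}$ and $\R^d$ the asymptotically cylindrical metrics $r^{-2}g$ and $s^2|dy|^2$, and denote by $H^k$ the corresponding Sobolev spaces. A smooth function on $M\setminus\{0\}$ is \emph{polyhomogeneous of order $i$} if it has an asymptotic expansion $\sum_{i'\ge i}r^{i'}q_{i'}(\log r,\vartheta)$ as $r\to0$, which can be differentiated termwise. Here $i'$ is an integer and $q_{i'}$ is a polynomial in $\log r$. On $\R^d$ we use the same definition with $s$ in place of $r$. Finally, set
\[
\cL_\inn(\psi,\mu):=\Big(s^{-d}\Big[\big(-\Delta-d(d+2)U^{p-1}\big)(s^{d-2}\psi)-\sum_l\mu_l\Xi_l\Big],\ \Big(\int\Xi_ls^{d-2}\psi\,dy\Big)_l\Big).
\]

\begin{lemma}\label{lem:model}
For $\beta\in\{\frac14,\frac12,\frac34\}$, the maps
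\[
\cP_\out\colon r^\beta H^{d+2}\to r^\beta H^d,\qquad
\cL_\inn\colon s^{-\beta}H^{d+2}\times\C^{d+1}\to s^{-\beta}H^d\times\C^{d+1}
\]
are isomorphisms. The inverse of the first preserves polyhomogeneity of order $1$, and the inverse of the second preserves polyhomogeneity of order $0$.
\end{lemma}

\begin{proof}
We have $0<\beta<d-2$, an interval which contains no indicial root. The formal adjoints correspond to the weight $d-2-\beta$, which lies in the same interval. Hence both maps are Fredholm of index zero \cite{LM}.

If $\xi=0$ and $\cP_\out\psi=0$, then $r^{2-d}\psi=o(r^{2-d})$ has a removable singularity, so it vanishes by coercivity. Small complex $\xi$ are handled by perturbation. If $\cL_\inn(\psi,\mu)=0$, testing against the $Z_l$ gives $\mu=0$. Then $s^{d-2}\psi=O(|y|^{2-d})$ is a combination of the $Z_l$, and the constraints force it to vanish.

On the ends, each operator differs from $\cL_0$ by terms with an expansion in positive integer powers of $r$ or $s$. Solutions with polyhomogeneous data are therefore polyhomogeneous, with exponents obtained by adding non-negative integers to the indicial roots and to the exponents of the data \cite[Section 7]{Mazzeo}. The weight excludes the exponents below $1$ in the first case and below $0$ in the second.
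\end{proof}

The two leading profiles are
\[
\phi_\inn:=s^{2-d}U,\qquad \phi_\out:=1-\cP_\out^{-1}(\cP_\out1).
\]
The first is positive and equals $(1+s^2)^{-\kappa}$ for $|y|\ge1$, a formula which we use to extend it to $M$. The second satisfies $\cP_\out\phi_\out=0$, and $\phi_\out-1$ is polyhomogeneous of order $1$. For $\xi=0$, the function $r^{2-d}\phi_\out$ is a positive multiple of the Green function of $P$. After shrinking $\D$, the real part of $\phi_\out$ is thus bounded below by a positive constant.

\subsection{Lyapunov--Schmidt reduction at complex scales}
For $q>1$ let
\[
\Omega^q_L:=\{\zeta\in\C\colon\Re\zeta>L,\ |\Im\zeta|<(\Re\zeta)^q\}.
\]

\begin{proposition}\label{prop:red}
There is $L_0$ such that, for real $\zeta>L_0$ and $\xi\in\D$, problem \eqref{eq:phi} has a solution $(\phi,\mu)$ with the following properties.
\begin{itemize}
\item[{\rm i)}] The functions $\mu(\zeta,\xi)$ and $E(\zeta,\xi):=\int_Ms^d\phi^{2^*}r^{-d}\,d{\rm Vol}_{g_\xi}$ extend holomorphically to $\Omega^4_{L_0}\times\D$, where $|\mu|+|E-E_0|\le Ce^{-\Re\zeta/20}$.
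\item[{\rm ii)}] For real $\xi$, the function $u_{\zeta,\xi}:=(\lambda^\kappa r^{2-d}\phi)\circ\Theta_\xi^{-1}$ is positive, $\int_M u_{\zeta,\xi}^{2^*}=E(\zeta,\xi)$, and
\[
\|u_{\zeta,\xi}-U_{\lambda,\xi}\|\le C\lambda^{1/3},\qquad\|u_{\zeta,\xi}-u_{\zeta,\xi'}\|\le\lambda^{-C}|\xi-\xi'| .
\]
\item[{\rm iii)}] If $\xi\colon(L,\infty)\to\D$ is a $C^1$ curve along which $\mu(\zeta,\xi(\zeta))=0$, then $E(\zeta,\xi(\zeta))=E_0$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the complex problem.} Fix a large real $L$. View $M$ as the union of an outer cap, a neck $[0,L]\times\S^{d-1}$ on which $x=e^{-\tau}\vartheta$, and an inner cap $\{|y|\le1\}$, where now $y=e^Lx$. Extend $\tau$ to the caps by constants. Let $r_L$ be the function $r$ associated with $\lambda=e^{-L}$. Sobolev norms on $M$ will refer to $r_L^{-2}g$, which has bounded geometry uniformly in $L$. Define
\[
\|(\psi,\mu)\|_X:=\|r_L^{-1/2}\psi\|_{H^{d+2}}+e^{L/2}|\mu|,\qquad\|(f,b)\|_Y:=\|r_L^{-1/2}f\|_{H^d}+e^{L/2}|b| .
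\]
Choose a smooth $\omega\colon\R\to[0,1]$ with $\omega=0$ on $(-\infty,-2]$, $\omega=1$ on $[2,\infty)$ and $0\le\omega'\le\frac12$. For $\zeta$ in the rectangle $R_L:=\{|\Re\zeta-L|<1,\ |\Im\zeta|<L^4\}$, set
\[
t(\tau):=\tau+(\zeta-L)\,\omega(\tau-L/2).
\]
Then $\Re t'\ge\frac12$, $|\Re t-\tau|\le1$, and every derivative of $t$ is $O(L^4)$.

We give a meaning to \eqref{eq:phi} for $\lambda=e^{-\zeta}$ as follows. On $\{\tau<L/2-2\}$ we use $\cP_\out$, the function $r(x)$, and $s=\lambda/r$. On $\{\tau>L/2+2\}$ we use $s^{-d}P_\xi^\lambda s^{d-2}$, the function $s(y)$, and $r=\lambda/s$. On the neck we use \eqref{eq:neck} with
\[
r=e^{-t(\tau)},\qquad s=e^{t(\tau)-\zeta},\qquad\partial_t=t'(\tau)^{-1}\partial_\tau .
\]
These definitions agree on the overlaps and are holomorphic in $\zeta\in R_L$. On the neck $|r|\asymp e^{-\tau}$ and $|s|\asymp e^{\tau-L}$. Powers of $\phi$ are taken with the principal branch. For real $\zeta$, the map $t$ is a change of variable and we recover the original problem.

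\emph{Step 2: an approximate solution.} Let $\chi_1+\chi_2+\chi_3=1$ be a partition of unity depending on $\tau$, with uniformly bounded derivatives. We take $\chi_1$ to decrease from $1$ to $0$ on $[L/4,L/4+1]$ and $\chi_3$ to increase from $0$ to $1$ on $[3L/4-1,3L/4]$. Put
\[
\phi_0:=\chi_1\phi_\out+\chi_2+\chi_3\phi_\inn .
\]
Its real part is bounded below by a positive constant, and it satisfies the constraints in \eqref{eq:phi}. Up to powers of $L$, the error in the equation for $(\phi_0,0)$ and its derivatives are $O(|s|^2)$ for $\tau\le L/4$, are $O(|r|^{3/4}+|s|^2)$ for $L/4\le\tau\le3L/4$, and are $O(|r|)$ for $\tau\ge3L/4$. The $Y$-norm of the error is therefore at most $L^Ce^{-L/16}$.

\emph{Step 3: the linearization.} Let $\cL\colon X\to Y$ be the linearization of \eqref{eq:phi} at $(\phi_0,0)$. We claim that it is invertible and that $\|\cL^{-1}\|\le L^C$.

First consider $\cL_0$ on $\R\times\S^{d-1}$, with $\partial_t=t'(\tau)^{-1}\partial_\tau$. On spherical harmonics of degree $\ell$, a solution of $\cL_0\psi=f$ is
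\[
\psi(\tau)=\frac1{2\ell+d-2}\Big(\int_{-\infty}^\tau e^{-(\ell+d-2)(t(\tau)-t(\sigma))}f(\sigma)t'(\sigma)\,d\sigma+\int_\tau^\infty e^{\ell(t(\tau)-t(\sigma))}f(\sigma)t'(\sigma)\,d\sigma\Big).
\]
Conjugate by $e^{\beta\Re t}$, with $\beta\in\{\frac14,\frac12,\frac34\}$. Since $\Re t'\ge\frac12$, the resulting kernel is bounded by $CL^4(\ell+1)^{-1}e^{-c(\ell+1)|\tau-\sigma|}$. By Young's inequality, the weighted $L^2$-norms of $(\ell+1)^2\psi$ and $(\ell+1)\partial_t\psi$ are at most $CL^4$ times that of $f$. Higher derivatives are estimated from the equation. Summing over $\ell$ gives a right inverse $e^{-\beta\tau}H^d\to e^{-\beta\tau}H^{d+2}$ of norm at most $L^C$.

Given $(f,b)\in Y$, solve
\[
\cP_\out\psi_1=\chi_1f,\qquad\cL_0\psi_2=\chi_2f,\qquad\cL_\inn(\psi_3,\mu)=(\chi_3f,b).
\]
Let $\tilde\chi_i$ be a cut-off in $\tau$ which equals $1$ within distance $L/8$ of the support of $\chi_i$ and vanishes beyond distance $L/8+1$. The supports of $\tilde\chi_1$ and $\tilde\chi_3$ avoid the region where the neck is bent. Set $\psi:=\sum\tilde\chi_i\psi_i$. Lemma \ref{lem:model} and the previous paragraph give $\|(\psi,\mu)\|_X\le L^C\|(f,b)\|_Y$.

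The difference $\cL(\psi,\mu)-(f,b)$ contains two kinds of terms. First, on the support of $\tilde\chi_i$, the coefficients of $\cL$ differ from those of the $i$-th model by $O(L^Ce^{-L/8})$, together with their derivatives. Second, there are the commutators with $\tilde\chi_i$, which are supported at distance at least $L/8$ from the corresponding source. Estimating $\psi_i$ with the weights $\beta=\frac12\pm\frac14$ gains a factor $e^{-L/32}$ on these terms. Hence
\[
\|\cL(\psi,\mu)-(f,b)\|_Y\le L^Ce^{-L/32}\|(f,b)\|_Y ,
\]
and a Neumann series gives a right inverse of norm at most $L^C$.

The operator $\cP$ is elliptic. Indeed, on the bent region the symbol $t'^{-2}\sigma^2+|\eta|^2$ of $\cL_0$ has modulus at least $L^{-C}(\sigma^2+|\eta|^2)$, whereas $r$ is exponentially small. So $\cL$ is Fredholm. Its index is constant on the connected set $R_L\times\D$ and vanishes for real parameters. The claim follows.

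\emph{Step 4: the nonlinear problem.} The space $H^{d+2}$ is an algebra, uniformly in $L$. Hence the nonlinear remainder in \eqref{eq:phi} is Lipschitz from $X$ to $Y$ with constant $L^Ce^{-L/40}$ on the ball $\mathcal B$ of radius $e^{-L/40}$ around $(\phi_0,0)$. By the contraction principle there is a unique solution $(\phi,\mu)\in\mathcal B$. It is holomorphic in $(\zeta,\xi)\in R_L\times\D$, it satisfies $\|(\phi-\phi_0,\mu)\|_X\le e^{-L/20}$, and
\begin{equation}\label{eq:apriori}
\|(\phi'-\phi,\mu'-\mu)\|_X\le L^C\,\|\text{error of $(\phi',\mu')$ in \eqref{eq:phi}}\|_Y,\qquad\forall(\phi',\mu')\in\mathcal B .
\end{equation}
The integral $E$ is continued by reading $r^{-d}d{\rm Vol}_{g_\xi}$ on the neck as $\sqrt{\det g_\xi}(r\vartheta)\,t'(\tau)\,d\tau\,d\vartheta$. The region $\{\tau\le3L/4\}$ contributes $O(L^Ce^{-dL/4})$ to it, and the rest contributes $E_0+O(e^{-L/20})$.

Let $\zeta\in R_L\cap R_{L'}$ be real. The constructions for $L$ and $L'$ then concern the same problem on $M$. Their norms are uniformly equivalent, and their approximate solutions differ by $O(L^Ce^{-L/16})$. By uniqueness they give the same solution. The identity theorem now shows that the two definitions of $(\mu,E)$ agree on all of $(R_L\cap R_{L'})\times\D$. The rectangles cover $\Omega^4_{L_0}$, and i) follows.

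For real parameters, $\phi$ is real by uniqueness, and it is positive. Both $\phi$ and $\lambda^{-\kappa}r^{d-2}U_{\lambda,\xi}\circ\Theta_\xi$ equal $\phi_\inn+O(r^{1/2})$, together with their first derivatives in the metric $r^{-2}g$. Thus
\[
\|u_{\zeta,\xi}-U_{\lambda,\xi}\|^2\le C\lambda^{d-2}\int_{\lambda/2}^1r^{2-d}\,dr\le C\lambda^{2/3}.
\]
The second estimate in ii) follows from the $C^2$-bound on $\phi$ and Cauchy's inequality in $\xi$.

Finally we prove iii). For real parameters, \eqref{eq:red} says that $I'(u_{\zeta,\xi})=\sum\mu_l\Xi_l^{\zeta,\xi}$, where $\Xi_l^{\zeta,\xi}:=\lambda^{\kappa-d}\Xi_l(\Theta_\xi^{-1}(\cdot)/\lambda)$. Writing $u=u_{\zeta,\xi}$, and ${\rm d}$ for the differential in $(\zeta,\xi)$, we obtain
\[
I(u)=(d-2)E+\frac12\sum_l\mu_l\int_M\Xi_l^{\zeta,\xi}u,\qquad{\rm d}\big(I(u)\big)=\sum_l\mu_l\int_M\Xi_l^{\zeta,\xi}\,{\rm d}u .
\]
In the variable $y$, these integrals involve only $\phi$, its first derivatives, $\Theta_\xi$ and $g_\xi$ on the inner cap. They therefore extend holomorphically in $(\zeta,\xi)$. We get an identity ${\rm d}E=\sum_l(\mu_l\,\alpha_l+e_l\,{\rm d}\mu_l)$ with holomorphic forms $\alpha_l$ and functions $e_l$, which persists for complex $\xi$. So $E$ is constant along the curve, and by i) the constant is $E_0$.
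\end{proof}

\subsection{Expansion in the scale}
\begin{proposition}\label{prop:exp}
Let $f$ be one of $\mu_0,\dots,\mu_d,E-E_0$. There are polynomials $f_j(\zeta,\xi)$ in $\zeta$, with coefficients bounded and holomorphic in $\xi\in\D$, such that for every $N$
\[
f(\zeta,\xi)=\sum_{j=1}^Ne^{-j\zeta}f_j(\zeta,\xi)+O(e^{-N\zeta})\qquad\text{as }\zeta\to+\infty\text{ in }\R .
\]
\end{proposition}

\begin{proof}
Blow up the point $(0,0)$ in $M\times[0,\lambda_0)$. The result is a manifold with corners. It has an outer face $\{s=0\}$, with interior $M\setminus\{0\}$, and an inner face $\{r=0\}$, with interior $\R^d$. Near the corner, $(r,s,\vartheta)$ are coordinates and $\lambda=rs$. The operator $\cP$ is a polynomial, with smooth coefficients, in vector fields tangent to the faces and to the level sets of $\lambda$.

Let $\cE^{i,j}$ be the space of polyhomogeneous functions on this manifold \cite{Melrose} whose exponents are integers, at least $i$ in $r$ and at least $j$ in $s$. Logarithms are allowed. Then $\cP\cE^{i,j}\subset\cE^{i,j}$ and $\cE^{i,j}\cE^{i',j'}\subset\cE^{i+i',j+j'}$. Since $\log r+\log s=-\zeta$, the terms of order $j$ at the outer face of an element of $\cE^{i,j}$ form a finite sum $\lambda^j\sum_k\zeta^kh_k(x)$, with $h_k$ polyhomogeneous of order $i-j$ on $M\setminus\{0\}$. Conversely, such a sum lies in $\cE^{i,j}$ after multiplication by a cut-off $\chi_\infty(y)$ which vanishes for $|y|\le2$ and equals $1$ for $|y|\ge3$. The same holds with the faces exchanged, using a cut-off $\chi_0(x)$ equal to $1$ near $0$.

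We construct $(\phi^N,\mu^N)$ satisfying the constraints in \eqref{eq:phi} exactly, and the equation up to an error in $\cE^{N,N}$. Start with
\[
\phi^1:=\phi_\inn+\chi_\infty(\phi_\out-1),\qquad\mu^1:=0 .
\]
This function restricts to $\phi_\inn$ and $\phi_\out$ on the two faces, so its error lies in $\cE^{1,1}$. All later corrections will lie in $\cE^{1,1}$. The real part of $\phi^N$ thus stays bounded below for small $\lambda$, and its powers are polyhomogeneous by Taylor's formula.

Suppose that the error is in $\cE^{N,N}$. Its leading part at the inner face is $\lambda^N\sum_k\zeta^kh_k(y)$, with $h_k$ of order $0$. By Lemma \ref{lem:model} we can solve $\cL_\inn(\psi_k,\nu_k)=(-h_k,0)$ with $\psi_k$ of order $0$. Add $\chi_0\lambda^N\sum\zeta^k\psi_k\in\cE^{N,N}$ to $\phi^N$, and add $\lambda^N\sum\zeta^k\nu_k$ to $\mu^N$. The linearized problem restricts to $\cL_\inn$ on the inner face, and the quadratic terms lie in $\cE^{2N,2N}$. So the new error is in $\cE^{N+1,N}$.

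The leading part of the new error at the outer face is $\lambda^N\sum_k\zeta^k\tilde h_k(x)$, with $\tilde h_k$ of order $1$. Solve $\cP_\out\tilde\psi_k=-\tilde h_k$ with $\tilde\psi_k$ of order $1$, and add $\chi_\infty\lambda^N\sum\zeta^k\tilde\psi_k\in\cE^{N+1,N}$. The constraints are unaffected. Since the nonlinearity carries the factor $s^2$, the error is now in $\cE^{N+1,N+1}$. This completes the induction. It uses only the two inverses of Lemma \ref{lem:model}, so the polydisc does not depend on $N$.

Take $L=\zeta$ in the proof of Proposition \ref{prop:red}. Then $\|(\phi^N-\phi_0,\mu^N)\|_X=O(L^Ce^{-L/8})$, with $C$ depending on $N$, and the error has $Y$-norm $O(\lambda^{N-1})$. By \eqref{eq:apriori}, $\|(\phi-\phi^N,\mu-\mu^N)\|_X=O(\lambda^{N-2})$. This gives the expansion of $\mu$.

Up to $O(\lambda^{N-2})$, the function $E$ is the integral of the polyhomogeneous density $s^d(\phi^N)^{2^*}r^{-d}d{\rm Vol}_{g_\xi}$ over a level set of $\lambda$. By the push-forward theorem \cite{Melrose}, such an integral has an expansion in the monomials $\lambda^j\zeta^k$ with integers $j,k\ge0$. The term with $j=0$ is $E_0$ by Proposition \ref{prop:red}.
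\end{proof}

\section{Quantitative stability}

We first prove a \L ojasiewicz inequality in a class of functions which contains $\mu$ and $E$. We then deduce Theorems \ref{thm:LS} and \ref{thm:main}.

\subsection{A quasi-analytic \L ojasiewicz inequality}
The following form of the Phragm\'en--Lindel\"of principle is essentially that of \cite{Il}.

\begin{lemma}\label{lem:PL}
Given $1<q'<q$ and $L$, there is $L'$ with the following property. If $f$ is holomorphic on $\Omega^q_L$, $|f|\le A$, and $f(\zeta)=O(e^{-N\zeta})$ on the real axis, then
\[
|f(\zeta)|\le Ae^{-N(\Re\zeta-L')/2}\qquad\text{on }\Omega^{q'}_{L'} .
\]
In particular, $f\equiv0$ if the hypothesis holds for every $N$.
\end{lemma}

\begin{proof}
Choose $1/q<\alpha<1/q'$ and let $\Psi(z):=z+z^\alpha$. For $\Re z\ge1$ we have $\Re\Psi(z)\ge\Re z+\cos(\alpha\pi/2)|z|^\alpha$ and $|\Psi(z)|\le2|z|$. So $\Psi$ maps some half-plane $\{\Re z\ge L_1\}$ into $\Omega^q_L$.

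The function $e^{N(z-L_1)}f(\Psi(z))$ has exponential type. It is bounded on the real axis, and it is bounded by $A$ on the line $\Re z=L_1$. By the Phragm\'en--Lindel\"of principle it is bounded in both quadrants, and hence it is bounded by $A$ in the half-plane.

On $\Omega_{L'}^{q'}$ we have $|\zeta|^\alpha=o(\Re\zeta)$ as $L'\to\infty$. For large $L'\ge2L_1$, Rouch\'e's theorem then gives $\zeta=\Psi(z)$ with $\Re z\ge\frac12\Re\zeta$, and the estimate follows.
\end{proof}

For $m\ge0$, consider the holomorphic functions $f$ on a set $\Omega^2_L\times\D$, with $\D\subset\C^m$ a polydisc centred at $0$, which are real for real arguments and satisfy
\begin{equation}\label{eq:class}
\Big|f-\sum_{j=0}^Ne^{-j\zeta}f_j\Big|\le C_Ne^{-(N+1/2)\Re\zeta},\qquad\forall N\ge0 .
\end{equation}
Here each $f_j$ is required to be holomorphic on $\{|\zeta|>L\}\times\D$, with $|f_j|\le C_j|\zeta|^{k_j}$ and $k_0=0$. Let $\cA_m$ be the set of germs of such functions, as $L$ increases and $\D$ shrinks.

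Powers of $\zeta$ are $O(e^{\epsilon\Re\zeta})$ on $\Omega_L^2$ for every $\epsilon>0$, so $\cA_m$ is a ring. It is stable under $\xi$-derivatives and real linear changes of $\xi$. Each $f\in\cA_m$ is bounded, and it converges uniformly to $f^0(\xi):=f_0(\infty,\xi)$ as $\Re\zeta\to\infty$.

Apply Lemma \ref{lem:PL}, with $q=4$ and $q'=2$, to the remainders of order $2N+2$ in Proposition \ref{prop:exp}. These remainders are bounded on $\Omega^4_{L_0}\times\D$ by Proposition \ref{prop:red}. We obtain
\begin{equation}\label{eq:member}
\mu_0,\dots,\mu_d,\ E-E_0\ \in\cA_d .
\end{equation}

We write $\xi=(\xi',\xi_m)$ and regard $\cA_{m-1}[\xi_m]$ as a subring of $\cA_m$.

\begin{lemma}\label{lem:W}
\begin{itemize}
\item[{\rm i)}] Every non-zero $f\in\cA_m$ can be written as $e^{-j\zeta}\zeta^kh$, with integers $j\ge0$ and $k$, and with $h\in\cA_m$, $h^0\not\equiv0$.
\item[{\rm ii)}] Suppose that $h\in\cA_m$ and that $h^0(0,\xi_m)$ vanishes to finite order $n\ge0$ at $0$. Then $h\cA_m$ contains a monic $W\in\cA_{m-1}[\xi_m]$ with $W^0(0,\xi_m)=\xi_m^n$, and $\cA_m=W\cA_m+\cA_{m-1}[\xi_m]$.
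\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:PL}, not all the $f_j$ vanish. Let $f_j$ be the first non-zero one, and let $k$ be the highest exponent in its Laurent series at $\zeta=\infty$. Then $h:=e^{j\zeta}\zeta^{-k}f$ satisfies \eqref{eq:class}, which proves i).

For ii), choose a small circle $\{|\xi_m|=\rho\}$ such that $0$ is the only possible zero of $h^0(0,\cdot)$ in the closed disc it bounds. For small $\xi'$ and large $\Re\zeta$, the function $h$ has $n$ zeros in this disc and is bounded away from zero on the circle. By the geometric series, $1/h$ has an expansion \eqref{eq:class} uniformly on the circle. Such expansions are preserved by products and by integration over the circle.

The power sums of the zeros are $\frac1{2\pi i}\oint\xi_m^k\,\partial_mh/h\,d\xi_m$, so they belong to $\cA_{m-1}$. Hence so do the coefficients of the monic polynomial $W$ with these zeros. Cauchy's formula shows that $W/h\in\cA_m$. Finally, for $f\in\cA_m$,
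\[
f=\frac W{2\pi i}\oint\frac{f(w)\,dw}{W(w)(w-\xi_m)}+\frac1{2\pi i}\oint\frac{f(w)}{W(w)}\,\frac{W(w)-W(\xi_m)}{w-\xi_m}\,dw ,
\]
where $w$ replaces the last variable. The first integral lies in $\cA_m$ and the second in $\cA_{m-1}[\xi_m]$.
\end{proof}

It is convenient to state the \L ojasiewicz inequality along a sequence. Fix a free ultrafilter on $\mathbb N$, to which the words ``for almost all $k$'' refer, and a positive sequence $\eta_k\to0$. Call a sequence $(x_k)$ \emph{negligible} if there is $\theta>0$ such that $|x_k|\le\eta_k^\theta$ for almost all $k$. If a product of two sequences is negligible, then so is one of the factors.

\begin{proposition}\label{prop:Loj}
Let $\zeta_k\to+\infty$ in $\R$ and $\xi_k\to0$ in $\R^m$, and assume that $e^{-\zeta_k}$ is not negligible. Consider the prime ideal
\[
\pp:=\{f\in\cA_m\colon f(\zeta_k,\xi_k)\text{ is negligible}\},
\]
and let $F\subset\pp$ be finite.
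\begin{itemize}
\item[{\rm i)}] There are $\tilde\xi_k\in\R^m$ such that $\tilde\xi_k-\xi_k$ is negligible and $f(\zeta_k,\tilde\xi_k)=0$ for all $f\in F$ and almost all $k$.
\item[{\rm ii)}] For all $b\in\cA_m\setminus\pp$ and $\rho>0$, there is a smooth curve $\xi\colon(L,\infty)\to\{|\xi|<\rho\}\subset\C^m$ such that $f(\zeta,\xi(\zeta))=0$ for all $f\in F$, and $b(\zeta,\xi(\zeta))\ne0$.
\end{itemize}
\end{proposition}

\begin{proof}
If $\pp=0$, then i) is trivial. For ii), write $b=e^{-j\zeta}\zeta^kh$ as in Lemma \ref{lem:W}, and take a constant curve at a point where $h^0\neq0$.

We now argue by induction on $m$, and assume that $\pp$ contains some $f\neq0$. Write $f=e^{-j\zeta}\zeta^kh$ as in Lemma \ref{lem:W}. Since $e^{-\zeta_k}$ is not negligible, $h\in\pp$. This is impossible if $m=0$, because then $h$ tends to a non-zero constant. So $m\ge1$. After a real linear change of variables we have $h^0(0,\xi_m)\not\equiv0$, and Lemma \ref{lem:W} provides a monic polynomial $W\in\pp$.

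The ideal $\pp':=\pp\cap\cA_{m-1}$ is the one associated with $(\zeta_k,\xi_k')$. Let $K$ be the fraction field of $\cA_{m-1}/\pp'$. The polynomials in $\pp$ generate a non-zero prime ideal of $K[\xi_m]$. Its irreducible generator can be represented by some $Q\in\pp\cap\cA_{m-1}[\xi_m]$ with leading coefficient $q\notin\pp'$. A polynomial belongs to $\pp$ if and only if $Q$ divides it in $K[\xi_m]$. In particular $\partial_mQ\notin\pp$.

Divide each $f\in F$ first by $W$ and then by $Q$, and clear denominators. For some $N$ we get
\begin{equation}\label{eq:div}
q^NW\in Q\cA_{m-1}[\xi_m]+\pp'[\xi_m],\qquad q^Nf\in Q\cA_m+\pp'\cA_m\quad\forall f\in F .
\end{equation}
If $b\notin\pp$, the remainder of $b\,\partial_mQ$ modulo $W$ is not in $\pp$, so it is coprime to $Q$ in $K[\xi_m]$. B\'ezout's identity then gives $b'\in\cA_{m-1}\setminus\pp'$ with
\begin{equation}\label{eq:bez}
b'\in b\,\partial_mQ\,\cA_m+Q\cA_m+W\cA_m+\pp'\cA_m .
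\end{equation}
Let $F'\subset\pp'$ be the finite set of elements of $\pp'$ which occur in these relations.

To prove i), let $\tilde\xi_k'$ be given by the inductive hypothesis for $F'$. Elements of $\cA_m$ are uniformly Lipschitz in $\xi$. So at the points $(\zeta_k,\tilde\xi_k',\xi_{k,m})$, the values of $Q$ are still negligible, while those of $\partial_mQ$ and $q$ are not. Thus, for some $\theta>0$ and almost all $k$, we have $|Q|\le\eta_k^{3\theta}$ and $|\partial_mQ|\ge\eta_k^\theta$ there. Since $\partial_m^2Q$ is bounded, the real polynomial $Q(\zeta_k,\tilde\xi'_k,\cdot)$ has a real root $\tilde\xi_{k,m}$ within distance $2\eta_k^{2\theta}$ of $\xi_{k,m}$. At $(\zeta_k,\tilde\xi_k)$ the function $Q$ and all elements of $F'$ vanish, while $q\ne0$. By \eqref{eq:div}, every $f\in F$ vanishes there.

To prove ii), apply the inductive hypothesis to $F'$ and $qb'$, with a small radius, and let $\xi'(\zeta)$ be the resulting curve. By the first relation in \eqref{eq:div}, every complex root of $Q(\zeta,\xi'(\zeta),\cdot)$ is a root of $W(\zeta,\xi'(\zeta),\cdot)$. These roots are as small as we wish if the radius is small and $\zeta$ is large. All the relations above therefore apply at them, and give $f=0$ for $f\in F$ and $b\,\partial_mQ\ne0$. In particular the roots are simple, so any one of them extends to a smooth function $\xi_m(\zeta)$ on a half-line.
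\end{proof}

\subsection{Stability near a bubble and proof of Theorem \ref{thm:LS}}
We need a standard consequence of the non-degeneracy of $U$. Say that $u$ is \emph{centred at} $(\lambda,\xi)$ if $u\circ\Theta_\xi$ satisfies the constraints in \eqref{eq:red}.

\begin{lemma}\label{lem:H1}
Let $\lambda_k=e^{-\zeta_k}\to0$, $\xi_k\to0$ and $\|u_k-U_{\lambda_k,\xi_k}\|\to0$.
\begin{itemize}
\item[{\rm i)}] After changing $\lambda_k$ and $\xi_k$ by $o(\lambda_k)$, the function $u_k$ is centred at $(\lambda_k,\xi_k)$ for large $k$.
\item[{\rm ii)}] Suppose that $u_k$ and $u_k'$ are both centred at $(\lambda_k,\xi_k)$, that $\|u_k-u_k'\|\to0$, and that $I'(u_k)-I'(u_k')=e_k+\sum_l\nu_{k,l}\,\Xi_l^{\zeta_k,\xi_k}$. Then $\|u_k-u_k'\|+|\nu_k|\le C\|e_k\|_{H^{-1}}$ for large $k$.
\end{itemize}
\end{lemma}

\begin{proof}
As functions of $(\lambda/\lambda_k,(\xi-\xi_k)/\lambda_k)$, the constraints for $u_k$ converge in $C^1_{\rm loc}$ to those for $U$. The latter vanish at $(1,0)$, with invertible Jacobian $(\int\Xi_lZ_{l'})$. This proves i).

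For ii), the difference $w_k:=u_k-u_k'$ solves $Pw_k-V_kw_k=e_k+\sum\nu_{k,l}\Xi_l^{\zeta_k,\xi_k}$, where $V_k-d(d+2)U_{\lambda_k,\xi_k}^{p-1}\to0$ in $L^{d/2}$. If the estimate fails, we can normalize this linear equation so that $\|w_k\|+|\nu_k|=1$ and $e_k\to0$. Along a subsequence $\nu_k\to\nu$, and the rescalings of $w_k$ converge weakly to some $w\in\dot W^{1,2}(\R^d)$ with
\[
-\Delta w-d(d+2)U^{p-1}w=\sum_l\nu_l\Xi_l,\qquad\int\Xi_lw=0\quad\forall l.
\]
Testing against the $Z_l$ gives $\nu=0$, and then $w=0$. Hence $\int V_kw_k^2\to0$. Coercivity gives $\|w_k\|\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LS}]
Since $I(U_{\lambda,z})=I_0+O(\lambda)$ and $I$ is Lipschitz on bounded sets, we have $|I(u)-I_0|\le C\mathfrak d(u)$. It thus suffices to estimate $\mathfrak d(u)$. If the theorem fails, there are $u_k$ with
\[
\|u_k-U_{\lambda_k,z_k}\|+\lambda_k\to0,\qquad\mathfrak d(u_k)>k\,\Gamma(u_k)^{1/k}.
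\]
Set $\eta_k:=(\mathfrak d(u_k)/k)^k$. Then $\Gamma(u_k)$ is negligible and $\mathfrak d(u_k)$ is not.

We may assume that $z_k$ converges, and we apply Section 2 at the limit point. By Lemma \ref{lem:H1} i), we may also assume that $u_k$ is centred at $(\lambda_k,\xi_k)$, with $\lambda_k=e^{-\zeta_k}$ and $\xi_k\to0$. Lemma \ref{lem:H1} ii), with $u_k'=u_{\zeta_k,\xi_k}$, gives
\begin{equation}\label{eq:close}
\|u_k-u_{\zeta_k,\xi_k}\|+|\mu(\zeta_k,\xi_k)|\le C\,\Gamma(u_k).
\end{equation}
By Proposition \ref{prop:red} ii), $\mathfrak d(u_k)\le C\Gamma(u_k)+C\lambda_k^{1/3}$. So $\lambda_k$ is not negligible, and Proposition \ref{prop:Loj} applies.

By \eqref{eq:member} and \eqref{eq:close}, every $\mu_l$ lies in $\pp$. We also have $E-E_0\in\pp$. Otherwise Proposition \ref{prop:Loj} ii) would give a curve along which $\mu=0$ and $E\ne E_0$, contrary to Proposition \ref{prop:red} iii).

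Proposition \ref{prop:Loj} i) now gives real points $\tilde\xi_k$, at negligible distance from $\xi_k$, such that $\mu=0$ and $E=E_0$ at $(\zeta_k,\tilde\xi_k)$ for almost all $k$. This means that $u_{\zeta_k,\tilde\xi_k}\in\mathcal S$. Therefore
\[
\mathfrak d(u_k)\le C\,\Gamma(u_k)+\lambda_k^{-C}|\xi_k-\tilde\xi_k| .
\]
The right-hand side is negligible, because $\lambda_k$ is not. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Away from bubbles we use the following result \cite[Proposition 3.2]{NP}. If $v$ is a positive extremal of \eqref{eq:HV}, there are $C_v,\gamma_v>0$ such that
\begin{equation}\label{eq:local}
\mathcal Q(u)-1\ge C_v\inf_{w\in\mathcal M}\|u-w\|^{2+\gamma_v}
\end{equation}
for all $u\ge0$ which are $W^{1,2}$-close to $v$ and have the same $L^{2^*}$-norm.

Take $a:=B^{\rm opt}/{\sf S}_d^2$. Since $U$ is a Euclidean extremal, $E_0^{2/2^*}={\sf S}_d^2\,d(d-2)E_0$. It follows that $\mathcal S\subset\mathcal M$. Suppose that the theorem fails. Then there are $u_k$ with $\int|u_k|^{2^*}=E_0$ and
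\begin{equation}\label{eq:contra}
\delta_k:=\mathcal Q(u_k)-1<\dist(u_k)^k/k .
\end{equation}
In particular, $\|u_k\|$ is bounded above and away from zero.

The functional $J(u):={\sf S}_d^2\langle Pu,u\rangle-\|u\|_{L^{2^*}}^2$ is non-negative and has a Lipschitz differential, so $\|J'(u)\|_{H^{-1}}^2\le CJ(u)$. By our normalization, $J'(u_k)=2{\sf S}_d^2I'(u_k)$. Hence
\[
\Gamma(u_k)\le C\delta_k^{1/2}.
\]
We can thus apply Struwe's decomposition \cite{Struwe,Hebey14}. Along a subsequence, $u_k$ is, up to $o(1)$ in $W^{1,2}$, the sum of a solution on $M$ and of finitely many rescaled non-zero solutions on $\R^d$. The integrals of the $2^*$-th powers of these pieces add up to $E_0$. By \eqref{eq:HV} and the Euclidean inequality, each non-zero piece contributes at least $E_0$, with equality only for extremals. So there is exactly one piece, and up to a change of sign one of two cases occurs.

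In the first case, $\|u_k-U_{\lambda_k,z_k}\|+\lambda_k\to0$. Theorem \ref{thm:LS} then gives $\dist(u_k)\le C\mathfrak d(u_k)\le C\delta_k^{\theta/2}$.

In the second case, $u_k$ converges strongly to a positive extremal $v$. Testing $I'(u_k)$ against the negative part $u_k^-$ gives $c\|u_k^-\|^2\le C\|u_k^-\|^{2^*}+\Gamma(u_k)\|u_k^-\|$. Since $u_k^-\to0$, this yields $\|u_k^-\|\le C\delta_k^{1/2}$. Applying \eqref{eq:local} to $|u_k|$, we get $\dist(u_k)\le C\delta_k^{1/(2+\gamma_v)}$.

Both conclusions contradict \eqref{eq:contra} for large $k$, since $\dist(u_k)\le1$.\qed

\section{Degenerate stability}

We now show that no power can work for all functions when the metric is merely smooth. Let $d\ge6$, and let $g_0$ be the round metric on $\S^d$. By a \emph{pair} $(g,V)$ we mean a smooth metric $g$ with the same volume form as $g_0$, together with a smooth function $V\ge0$. We require that both be invariant under the antipodal map and that $(g,V)$ be $C^2$-close to $(g_0,0)$. Set
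\[
D_{g,V}(u):=\int\big(|\nabla u|_g^2+(c_d{\rm R}_g+V)u^2\big)-{\sf S}_d^{-2}\|u\|_{L^{2^*}}^2 .
\]
Call a pair \emph{strict} if $D_{g,V}(u)\ge\int\psi_0u^2$ for all $u$, where $\psi_0\ge0$ is continuous and not identically zero. In that case $D_{g,V}(u)>0$ for all $u\ne0$. Indeed, if $D_{g,V}(u)=0$, then $|u|$ is a minimizer, and so it is positive everywhere by the maximum principle.

\subsection{Creating an almost extremal function}
\begin{lemma}\label{lem:step}
Let $(g,V)$ be a strict pair which equals $(g_0,0)$ on a non-empty symmetric open set $O$, and let $j\in\mathbb N$. Then there are a strict pair $(g',V')$, equal to $(g,V)$ outside $O$ and arbitrarily close to it in $C^j$, and a function $u$ such that
\[
\|u\|_{L^{2^*}}=1,\qquad D_{g',V'}(u)<(\|u\|_{L^2}/j)^j .
\]
\end{lemma}

\begin{proof}
Choose an even trace-free symmetric tensor $h$, with compact support $K\subset O$, such that the linearization of the Weyl tensor in the direction $h$ is not zero. Let $g_\epsilon:=g\exp(\epsilon h)$. Choose an even $\psi\in C_c^\infty(O)$ with $\psi\ge0$ and $\psi=1$ on an open neighbourhood $K'$ of $K$. Write $D_{\epsilon,t}:=D_{g_\epsilon,V+t\psi}$.

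Whenever $D_{\epsilon,t}$ takes a negative value, Aubin's theorem \cite{Aubin2} provides a positive minimizer $u_{\epsilon,t}$ of the associated Sobolev quotient. We scale it so that it is a critical point of $I$ for the metric $g_\epsilon$ and the potential $a=c_d{\rm R}_{g_\epsilon}+V+t\psi$. Then $D_{\epsilon,t}(u_{\epsilon,t})<0$ and $c\le\int u_{\epsilon,t}^{2^*}<E_0$.

\emph{Claim.} There is $\epsilon_0>0$ with the following property. If $\epsilon_k\to\epsilon\in[0,\epsilon_0]$, $t_k\to t\in(0,1]$, and the functions $u_k:=u_{\epsilon_k,t_k}$ are defined, then a subsequence converges strongly in $W^{1,2}$.

Suppose not. By Struwe's decomposition, along a subsequence $\|u_k-U_{\lambda_k,z_k}\|\to0$ with $\lambda_k\to0$ and $z_k\to z$. We write $D_k:=D_{\epsilon_k,t_k}$ and distinguish two cases.

Assume first that $z\in K'$. The proof of Lemma \ref{lem:H1} applies unchanged to smoothly converging metrics and potentials, with normal coordinates in place of $\Theta_\xi$. The bubble $U_k:=U_{\lambda_k,z_k}$ is centred in these coordinates, and we may assume that $u_k$ is centred too. The usual expansions \cite{Aubin2} give, as $d\ge5$,
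\[
\Gamma(U_k)+\|D_k'(U_k)\|_{H^{-1}}=o(\lambda_k),\qquad D_k(U_k)=\Big(t\int_{\R^d}U^2+o(1)\Big)\lambda_k^2 .
\]
Hence $\|u_k-U_k\|=o(\lambda_k)$ and $D_k(u_k)=D_k(U_k)+o(\lambda_k^2)>0$, a contradiction.

Assume now that $z\notin K'$. By elliptic regularity, $u_k\to0$ locally uniformly away from $z$. Apply Harnack's inequality and the gradient estimate outside a ball around $z$, whose radius is small and depends only on $K$, $K'$ and $\psi_0$. For large $k$ we get $\|u_k\|_{W^{1,2}(K)}^2\le C\int\psi_0u_k^2$, with $C$ independent of $z$, $\epsilon$ and $t$. Therefore
\[
0>D_k(u_k)\ge D_{g,V}(u_k)-C\epsilon_k\|u_k\|_{W^{1,2}(K)}^2\ge(1-C\epsilon_k)\int\psi_0u_k^2 ,
\]
which is impossible if $\epsilon_0$ is small. The claim is proved.

Fix a small $t_0>0$. Then $D_{\epsilon,t_0}\ge0$ for all small $\epsilon$. Otherwise the claim would give $u\ne0$ with $D_{0,t_0}(u)\le0$, contrary to strictness. Fix such an $\epsilon>0$. The Weyl tensor of $g_\epsilon$ does not vanish identically on $O$, where $V=0$. Since $d\ge6$, Aubin's local test functions \cite{Aubin2} show that $D_{\epsilon,0}$ takes negative values. Hence
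\[
t_*:=\min\{t\ge0\colon D_{\epsilon,t}\ge0\}\in(0,t_0].
\]
The claim, applied with $t_k\uparrow t_*$, gives $u\neq0$ with $D_{\epsilon,t_*}(u)=0$, and we normalize it in $L^{2^*}$. For $t>t_*$ we have $D_{\epsilon,t}(w)\ge(t-t_*)\int\psi w^2$ for all $w$, with equality at $w=u$. So $(g_\epsilon,V+t\psi)$ is the required pair when $t-t_*$ is small enough.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}
Choose a small even function $V_0\ge0$, not identically zero, which vanishes on pairwise disjoint non-empty symmetric open sets $O_1,O_2,\dots$ By the sharp Sobolev inequality on the sphere, the pair $(g_0,V_0)$ is strict. Apply Lemma \ref{lem:step} successively in $O_1,O_2,\dots$ This produces strict pairs $(g_j,V_j)$ and functions $u_j$.

The set $\mathcal K_j:=\{u\colon\|u\|_{C^2}\le j,\ \|u\|_{L^2}\ge1/j\}$ is precompact in $C^1$, so $D_{g_j,V_j}$ has a positive infimum on it. We take each perturbation so small that the pairs converge smoothly to a pair $(g,V)$ for which, for every $j$,
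\[
D_{g,V}\ge0,\qquad D_{g,V}>0\ \text{ on }\mathcal K_j,\qquad D_{g,V}(u_j)\le(\|u_j\|_{L^2}/j)^j .
\]
A non-zero function annihilating $D_{g,V}$ would be smooth, and so would belong to some $\mathcal K_j$. Hence there is none.

It remains to make the potential constant. Minimize the Sobolev quotient of the operator $-\Delta_g+c_d{\rm R}_g+V$ among even functions. Since $(g,V)$ is close to $(g_0,0)$, testing with constants shows that the infimum is less than $2^{2/d}{\sf S}_d^{-2}$. This is the threshold for concentration at a pair of antipodal points, so the infimum is attained \cite{Lions}. We obtain a smooth $\varphi>0$ with $(-\Delta_g+c_d{\rm R}_g+V)\varphi=\varphi^p$. In the metric $\tilde g:=\varphi^{p-1}g$, conformal covariance gives
\[
D_{g,V}(\varphi w)=\|\nabla w\|_{L^2(\tilde g)}^2+\|w\|_{L^2(\tilde g)}^2-{\sf S}_d^{-2}\|w\|_{L^{2^*}(\tilde g)}^2 .
\]
Thus $B^{\rm opt}\le{\sf S}_d^2$ for $\tilde g$. The functions $w_j:=u_j/\varphi$ show that equality holds. It follows that $\mathcal M=\varnothing$ and that
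\[
\mathcal Q(w_j)-1\le(C\|w_j\|_{L^2}/j)^j .
\]
The norms $\|w_j\|$ are bounded. Since $\|U_{\lambda,z}\|_{L^2}\le C\lambda\|U_{\lambda,z}\|$ and $\mathcal M=\varnothing$, we have $\|w_j\|_{L^2}\le C\dist(w_j)$. Therefore $\mathcal Q(w_j)-1\le(C\dist(w_j)/j)^j$ with $0<\dist(w_j)\le1$. This is incompatible with \eqref{eq:main} for any $C>0$ and $\gamma\ge0$.\qed

\end{document}
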